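\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sh}{\mathord}{mcy}{"58}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\ran}{r_{\mathrm{an}}}
\newcommand{\op}[1]{\operatorname{#1}}
\numberwithin{equation}{section}

\begin{document}

\title[Analytic rank stability]{Analytic rank stability of elliptic curves in\\ extensions with prescribed Galois group}
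\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rank stability, Artin twists, Selmer groups, Iwasawa theory, Malle's conjecture}
\subjclass[2020]{11G05, 11G40, 11R23, 11R45}

\begin{abstract}
Let $E_{/\Q}$ be a semistable elliptic curve of arbitrary rank. Let $G$ be a finite group whose order has no prime factor in an explicit set of density zero depending on $E$. We show that there are infinitely many Galois extensions $L/\Q$ with group $G$ such that $L(E,\rho,1)\neq 0$ for every nontrivial irreducible representation $\rho$ of $G$, and $E(L)=E(\Q)$. If $E$ has analytic rank at most one, it follows that $E_{/L}$ satisfies the rank part of the Birch and Swinnerton-Dyer conjecture and has finite Tate--Shafarevich group. We also bound the number of such fields from below. For nilpotent $G$, the bound has the exponent predicted by Malle.
\end{abstract}

\maketitle

\section{Introduction}

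\subsection{The setting and earlier work}
Let $E$ be an elliptic curve over a number field $F$. The group $E(F)$ is finitely generated, and the Birch and Swinnerton-Dyer conjecture predicts that its rank equals the \emph{analytic rank}
\[\ran(E/F):=\op{ord}_{s=1}L(E_{/F},s).\]
It also predicts that the Tate--Shafarevich group $\Sh(E/F)$ is finite.

Suppose that $E$ is defined over $\Q$ and that $L/\Q$ is Galois with group $G$. Then
\[L(E_{/L},s)=\prod_\rho L(E,\rho,s)^{\dim\rho},\]
where $\rho$ runs over the irreducible representations of $G$. The problem of rank stability therefore has two forms. The algebraic form asks for fields $L$ with $\op{rank}E(L)=\op{rank}E(\Q)$. The analytic form asks that the values $L(E,\rho,1)$, for $\rho\neq 1$, be simultaneously nonzero. When $|G|$ is odd, no such $\rho$ is self-dual, so no root number forces a zero.

The algebraic form is approached through Selmer groups. Mazur and Rubin \cite{MR} treat cyclic extensions of prime power degree, and Smith \cite{Smith} determines the distribution of $p^\infty$-Selmer groups in many families of twists of order $p$. Pathak and Ray \cite{PR1} consider groups $B\ltimes\Z/p^n\Z$ with $B$ abelian, and in \cite{PR2} they consider $p$-groups. Both papers assume that the $p$-Selmer group over the base field vanishes, so that the rank is zero.

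For cyclic extensions, the analytic form is the subject of conjectures of David, Fearnley and Kisilevsky \cite{DFK}. Fearnley, Kisilevsky and Kuwata \cite{FKK} found nonvanishing twists of large prime order when $L(E,1)\ne0$. Kriz and Nordentoft \cite{KN} went much further with their horizontal $p$-adic $L$-functions. Most recently, Fischer and Nordentoft \cite{FN} handled arbitrary abelian groups $G$, for curves of analytic rank zero without rational isogenies. For non-abelian $G$, the $L$-functions involved have unbounded degree, and the fields themselves must be built by solving embedding problems.

One also wants to know how many stable fields there are. Malle's conjecture predicts that the number of Galois extensions of $\Q$ with group $G$ and $|\Delta_L|\leq x$ is $x^{a(G)+o(1)}$, where $a(G)=\frac{p}{(p-1)|G|}$ and $p$ is the least prime factor of $|G|$. Kl\"uners and Malle \cite{KM} proved this for nilpotent groups. The comparison of stable fields with Malle's count is a theme of \cite{PR1}, which is our starting point.

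In this paper we prove both forms of stability, with no restriction on the rank of the curve. The only restriction on $G$ concerns the primes dividing its order.

\subsection{Statement of the main result}
Throughout, $E_{/\Q}$ is a semistable elliptic curve with conductor $N$ and minimal discriminant $\Delta_E$. We call a prime $p\geq 7$ \emph{admissible} if
\begin{itemize}
\item $E$ has good ordinary reduction at $p$,
\item the representation $\G_\Q\to\op{Aut}(E[p])$ is surjective, and
\item $p\nmid\op{ord}_\ell(\Delta_E)$ for every prime $\ell\mid N$.
\end{itemize}
By theorems of Serre \cite{Serre1,Serre2}, the admissible primes have density one, and for such primes $\G_\Q$ surjects onto $\op{Aut}(T_pE)$.

\begin{theorem}\label{main}
Let $G$ be a nontrivial finite group such that every prime factor of $|G|$ is admissible, and let $S$ be a finite set of primes. There are infinitely many Galois extensions $L/\Q$ with group $G$, split at all primes of $S$, with the following properties.
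\begin{enumerate}
\item $\ran(E/L)=\ran(E/\Q)$.
\item For every nontrivial irreducible representation $\rho$ of $G$, the function $L(E,\rho,s)$ is holomorphic and nonzero at $s=1$.
\item $E(L)=E(\Q)$.
\end{enumerate}
Moreover, let $N_G(E;x)$ be the number of such fields with $|\Delta_L|\leq x$. If $G$ has a nontrivial normal $p$-subgroup, then
\[N_G(E;x)\gg x^{\frac{p}{(p-1)|G|}}\,(\log x)^{-1}.\]
\end{theorem}

This follows from Theorem \ref{existence}, Lemma \ref{heilbronn} and Theorem \ref{count}. For nilpotent $G$ we may take $p$ to be the least prime factor of $|G|$. The exponent is then $a(G)$, which is best possible.

The fields $L$ are totally real of odd degree, and $E_{/L}$ is modular. Zhang's extension \cite{Zhang} of the theorems of Gross--Zagier and Kolyvagin therefore gives the second part of the following.

\begin{corollary}
Let $L$ be as in Theorem \ref{main}. If $\op{rank}E(\Q)=\ran(E/\Q)$, then $\op{rank}E(L)=\ran(E/L)$. If $\ran(E/\Q)\leq 1$, then this equality holds and $\Sh(E/L)$ is finite.
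\end{corollary}

Some hypothesis on $G$ is necessary. If $E$ has root number $-1$ and $n$ is large, every $(\Z/2\Z)^n$-extension contains a real quadratic field split at the primes dividing $N$, and the analytic rank grows there. One expects the theorem to hold for all $E$ and all $G$ of odd order, but we do not prove this. Semistability and the exclusion of supersingular primes come from the Iwasawa-theoretic input. The groups in \cite{PR1} have even order, so Theorem \ref{main} does not contain the main result of that paper.

\subsection{Method of proof}
The group $G$ is solvable, and we build $L$ along a chief series. Each step is an elementary abelian $p$-extension of a totally real field $M$. Neukirch's theorem \cite{Neu} supplies one solution of the embedding problem, which we then twist. There are two main tasks.

The first is to make the new part of the $p^\infty$-Selmer group finite. In Section \ref{s2} we describe this group by a square matrix which varies with the twist. In Section \ref{s3} we construct twists which change the matrix by an arbitrarily small amount and yet increase its rank. The small change is a $(k+1)$-fold difference over a cube of twists, and it is governed by an iterated commutator. That principle is due to Smith \cite{Smith}. We remove the lower differences with the Chevalley--Warning theorem, in the spirit of Shafarevich's shrinking process \cite[\S9.6]{NSW}.

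The second task, carried out in Section \ref{s4}, is to pass from Selmer groups to $L$-values. The rank zero converse theorem over $L$ does not apply, since $E$ may have large rank. Instead we use Wan's divisibility \cite{Wan} in the main conjecture, over the compositum of many candidate extensions of $M$. It bounds the total number of vanishing twists by a constant that is independent of the number of candidates. Hence some candidate has no vanishing twist. Wan's theorem has been applied to base changes before, for a different purpose, in \cite{Wan} and \cite{BCS}.

In Section \ref{s5} we obtain many fields from one, using an idea of Kriz and Nordentoft \cite{KN}.

\section{\bf Selmer groups in families of twists of order $p$}\label{s2}

Let $p$ be an odd prime, fix a primitive $p$-th root of unity $\zeta$, and put $z:=\zeta-1$. Let $\cO\ni\zeta$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$. We use $\zeta$ to identify the group $\mu_p$ with $\F_p$. At a prime $u\nmid p$ of $\overline{\Q}$, we write $t_u$ for an element of the inertia group whose image under the tame character to $\mu_p$ is $\zeta$.

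Let $F$ be a totally real field, $E'_{/F}$ an elliptic curve, and $\psi$ a representation of $\G_F$ over $\cO[1/p]$ with finite image of odd order. Let $T$ be a stable lattice in $W:=V_pE'\otimes\psi$, and put $T^*:=\op{Hom}(T,\cO(1))$ and $W^*:=T^*[1/p]$. We assume that some element of $\G_F$ acts as $-1$ on both $T$ and $T^*$.

Let $S$ be a finite set of rational primes containing $p$, outside which $T$ is unramified. Following \cite{MR}, a prime $u$ of $F$ outside $S$ is \emph{silent} if its norm is $1$ modulo $p$ and its Frobenius has no eigenvalue $1$ on $T/\varpi$. In that case $H^i(F_u,T/\varpi)=0$ for all $i$.

\begin{definition}
A \emph{twist} is a pair $(A,\kappa)$, where $A$ is a finite local $\cO$-algebra with residue field $\F$, and $\kappa:\G_F\to A^\times$ is a character such that
\begin{itemize}
\item $\kappa^p=1$,
\item $\kappa$ is trivial on the decomposition groups above $S$, and
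\item $\kappa$ is ramified only at silent primes.
\end{itemize}
We put $T_A:=T\otimes A(\kappa)$ and $T_A^*:=T^*\otimes A(\kappa^{-1})$.
\end{definition}

For $u$ above $S$, let $H^1_f(F_u,T)$ be the preimage of the Bloch--Kato subspace of $H^1(F_u,W)$. The group $\op{Sel}(T_A)$ consists of the classes in $H^1(F,T_A)$ that are unramified outside $S$ and lie in the image of $H^1_f(F_u,T)\otimes A$ for all $u$ above $S$. We define $\op{Sel}(T_A^*)$ in the same way.

\begin{proposition}\label{matrix}
Let $s:=\dim_\F\op{Sel}(T/\varpi)$. For each twist there is an $s\times s$ matrix $\bM_A$, with entries in the maximal ideal of $A$, together with identifications
\[\op{Sel}(T_A)=\ker\bM_A,\qquad \op{Sel}(T_A^*)=\ker\bM_A^{t}.\]
These data are compatible with homomorphisms of twists. If $A'\to A$ is surjective, a choice of the data for $A$ lifts to one for $A'$. For $A=\cO$, the corank of $\bM_A$ is $\dim H^1_f(F,W\otimes\kappa)$.
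\end{proposition}

\begin{proof}
For $u$ above $S$, let $C_u$ be a free resolution of $H^1_f(F_u,T)$ placed in degrees $0$ and $1$, with a map to the local cochain complex inducing the inclusion. We have $H^0(F_u,T)=0$, and $H^1(F_u,T)/H^1_f(F_u,T)$ is torsion-free. Since $\kappa$ is trivial at $u$, the map $C_u\otimes A\to R\Gamma(F_u,T_A)$ is therefore bijective on $H^0$ and injective on $H^1$. At the primes where $\kappa$ ramifies, the local complexes are acyclic.

The Selmer complex \cite{Nek1} with these local conditions is perfect, commutes with base change, and has first cohomology group $\op{Sel}(T_A)$. The conditions for $T$ and $T^*$ are exact orthogonal complements. By \cite[Theorem 6.3.4]{Nek1}, the two Selmer complexes are dual, up to a shift by $3$. Neither $T/\varpi$ nor $T^*/\varpi$ has invariants. So the minimal model has the form $A^s\to A^{s'}$, in degrees $1$ and $2$. The formula of Greenberg and Wiles gives
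\[s-s'=\dim H^1_f(F,W)-\dim H^1_f(F,W^*)=[F:\Q]\dim\psi-\sum_{u\mid\infty}\dim H^0(F_u,W)=0.\]
Take $\bM_A$ to be the differential. Minimal models are unique up to isomorphism, and bases lift along surjections. This gives the remaining assertions.
\end{proof}

We next compute the first order variation of this matrix. Let $(A,\kappa)$ be a twist with $\varpi A=0$ and $\bM_A=0$. Take $x\in\op{Sel}(T_A)=A^s$ and $y\in\op{Sel}(T_A^*)=A^s$. The class $x\cup y\in H^2(F,A(1))$ is locally trivial everywhere. By the Brauer--Hasse--Noether theorem, $x\cup y=de$ for a $1$-cochain $e$.

The triple $(x,y,e)$ defines a block upper triangular representation $r$ of $\G_F$, with finite image and with diagonal blocks $A(1)$, $T_A^*$ and $A$. We say that $c\in\G_F$ is a \emph{corner element} if $r(c)$ differs from the identity only in the upper right entry. If $\sigma$ and $\sigma'$ act trivially on the diagonal blocks, then $[\sigma,\sigma']$ is a corner element, and
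\begin{equation}\label{commutator}
e([\sigma,\sigma'])=\pm\big(\langle x(\sigma'),y(\sigma)\rangle-\langle x(\sigma),y(\sigma')\rangle\big).
\end{equation}
Here and below, $\pm$ is a sign depending only on conventions.

\begin{proposition}\label{variation}
Let $\lambda:\G_F\to\F_p$ be a character which vanishes on the decomposition groups above $S$ and at the primes ramified in $r$. Suppose that for each prime $u$ ramified in $\lambda$ we have $r(\op{Frob}_u)=r(\gamma_uc_u)$, where $c_u$ is a corner element, and $\gamma_u$ generates a pro-$2$ group and acts as $-1$ on $T_A$ and $T_A^*$. Write $YB$ for the matrix of the twist $\big(A[Y]/(Y^2),\,\kappa\cdot(1+Y\lambda)\big)$. Then
\[y^tBx=\pm\sum_{u\text{ ramified in }\lambda}\lambda(t_u)\,e(c_u).\]
\end{proposition}

\begin{proof}
The matrix $B$ is the connecting map of the sequence $0\to T_A\to T_{A[Y]/(Y^2)}\to T_A\to0$. So $y^tBx$ is the Cassels--Tate pairing attached to this sequence, which has the following standard description; see \cite[Chapters 10--11]{Nek1} and \cite{MS}. For each prime $u$, choose a local cocycle $x+Yx_u$ satisfying the local condition. Then $dx_u=-\lambda\cup x$, and
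\[y^tBx=\pm\sum_u\op{inv}_u(\lambda\cup e-x_u\cup y).\]
If $\lambda$ vanishes at $u$, we take $x_u=0$, and the term is zero. If $\lambda$ and $r$ are both unramified at a prime $u$ outside $S$, then the local cocycle is unramified, and the term is again zero.

Suppose that $\lambda$ ramifies at $u$. Then $u$ is silent, so the term does not depend on $x_u$. It is also unchanged if we conjugate $r$ by a block unipotent matrix. Indeed, the substitution $(x,e,x_u)\mapsto(x+da,\,e+a\cup y,\,x_u+\lambda\cup a)$ preserves the cocycle. The substitution $(y,e)\mapsto(y+db,\,e-x\cup b)$ adds $d(x_u\cup b)$ to it.

Since $r(\gamma_u)$ has order prime to $p$, we may thus assume that it is block diagonal. Then $x$ and $y$ vanish on the decomposition group at $u$, and $e$ restricts to the unramified character taking $\op{Frob}_u$ to $e(c_u)$. The term is the tame symbol $\op{inv}_u(\lambda\cup e)=\pm\lambda(t_u)e(c_u)$.
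\end{proof}

Our families of twists will be defined over the local rings
\[R_n:=\cO[X_1,\dots,X_n]/(X_1^2-zX_1,\dots,X_n^2-zX_n).\]
For $\theta\in R_n$ and $J\subseteq\{1,\dots,n\}$, let $\theta(J)\in\cO$ be obtained by setting $X_i=z$ for $i\in J$ and $X_i=0$ otherwise. We call this the value at the \emph{vertex} $J$. Elements of $R_n$ are determined by their values, so $(1+X_i)^p=1$.

\begin{lemma}\label{CW}
For each $m\geq1$ there is a constant $D=D(\cO,m)$ with the following property. If $\theta_1,\dots,\theta_b\in R_n$ and $n>Db$, then there is a nonempty set $J$ such that $\theta_l(J)\equiv\theta_l(\emptyset)\pmod{p^m}$ for all $l$.
\end{lemma}

\begin{proof}
Let $(a_i)\in\{0,1\}^n$ be the indicator vector of $J$. Modulo $p^m$, the difference $\theta_l(J)-\theta_l(\emptyset)$ is a polynomial in the $a_i$ of degree less than $m(p-1)$, without constant term. In a $\Z_p$-basis of $\cO$, the conditions become $b\op{rank}_{\Z_p}\cO$ congruences $P(a)\equiv0\pmod{p^m}$, where each $P$ has nonnegative integer coefficients.

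By Lucas' theorem, such a congruence holds exactly when $\binom{P(a)}{p^j}\equiv0\pmod p$ for $0\leq j<m$. On $\{0,1\}^n$, each of these binomial coefficients is a multilinear polynomial with integer coefficients, without constant term, and of degree at most $mp^m$. Substitute $a_i=b_i^{p-1}$ with $b_i\in\F_p$ and apply the Chevalley--Warning theorem.
\end{proof}

\section{\bf Selmer stability in extensions with elementary abelian kernel}\label{s3}

In this section we fix the following data:
\begin{itemize}
\item an admissible prime $p$, a positive integer $n_0$ and an imaginary quadratic field $K$;
\item a group $\widetilde H$ of odd order with a normal elementary abelian $p$-subgroup $U$;
\item a homomorphism $\pi:\G_\Q\to\widetilde H$ which surjects onto $H:=\widetilde H/U$.
\end{itemize}
Let $L_\pi$ be the field cut out by $\pi$, and $M\subseteq L_\pi$ the field with group $H$. Both are totally real. We assume that $L_\pi K$ is unramified at the primes dividing $Np$. Let $S$ be a finite set containing the prime factors of $Npn_0$ and the primes ramified in $L_\pi K$.

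A class $\xi\in H^1(\Q,U)$ gives a homomorphism $\xi\pi:g\mapsto\xi(g)\pi(g)$, well defined up to conjugation by $U$.

\begin{definition}
The class $\xi$ is \emph{allowable} if it is locally trivial at the primes of $S$, and every prime $v$ at which it ramifies satisfies the following conditions:
\begin{enumerate}
\item[(a)] $v$ splits completely in $L_\pi K(\mu_{n_0})$;
\item[(b)] $\op{Frob}_v$ acts as $-1$ on $E[p]$;
\item[(c)] $\xi$ maps a decomposition group at $v$ onto a group of order $p$.
\end{enumerate}
A \emph{modification} of $\pi$ is obtained by a finite chain of twists by allowable classes. At each stage, $S$ is enlarged to include the new ramified primes.
\end{definition}

We call $\pi$ \emph{full} if $U$ is generated, as an $H$-module, by the images of those inertia groups that map into $U$. A full homomorphism is surjective, and its modifications are full.

\begin{theorem}\label{selmer}
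There is a full modification $\pi'$ of $\pi$ such that
\[H^1_f\big(MK,\,V_pE\otimes(\chi\circ\pi')\big)=0\]
for every nontrivial character $\chi:U\to\mu_p$.
\end{theorem}

We begin by constructing allowable classes. The fields $L_\pi K$ and $\Q(E[p^\infty])$ have no ramified prime in common, so they are linearly disjoint. Let $\Omega_\infty$ be their compositum. As $-1$ is a commutator in $\op{GL}_2(\Z_p)$, some commutator in $\G_{L_\pi K}$ acts as $-1$ on $T_pE$. Let $\gamma_0$ be its pro-$2$ component. Then $\gamma_0$ acts as $-1$ on $T_pE$, and it fixes $L_\pi K$, all roots of unity, and all abelian $p$-extensions of $M(\mu_p)$.

The proof of the next lemma uses Neukirch's device of two auxiliary primes \cite{Neu}.

\begin{lemma}\label{classes}
Let $S'\supseteq S$ be finite, let $\Omega/\Q$ be a finite Galois extension, let $c$ lie in the commutator subgroup of $\G_{\Omega_\infty}$, and let $0\neq\tau\in U$. There is an allowable class $\xi$ with the following properties.
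\begin{enumerate}
\item[(i)] It is locally trivial on $S'$, and $\xi(\G_M)$ lies in the submodule generated by $\tau$.
\item[(ii)] It ramifies at exactly two primes. Above each of them is a prime $u$ of $\overline\Q$ such that $\xi(t_u)=\tau$ and $\op{Frob}_u=\gamma_0c$ on $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enlarge $S'$ so that $\Omega$ is unramified outside $S'$ and $\cO_{M,S'}$ is a principal ideal domain. Then enlarge $\Omega$ to contain $L_\pi K(\mu_{n_0},E[p])$ and the $p$-th roots of all units of $\cO_{M,S'}$.

Let $u$ be a prime outside $S'$ with Frobenius $\gamma_0c$ on $\Omega$, lying over the prime $w$ of $M$. All $S'$-units are $p$-th powers modulo $w$. By class field theory there is a character $\varphi_w:\G_M\to\F_p$, ramified exactly at $w$ and locally trivial above $S'$, with $\varphi_w(t_u)=1$. For a prime $(\alpha)\neq w$ of $\cO_{M,S'}$, its value on $\op{Frob}_{(\alpha)}$ is $\pm$ the $p$-th power residue symbol of $\alpha$ at $u$.

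We choose such primes $w_1,w_2,\dots$ successively, over distinct rational primes. Put $s_i(h):=\varphi_{w_i}(\op{Frob}_{hw_i})$ for $1\neq h\in H$. When choosing $w_j$, we require that
\begin{equation}\label{mutual}
\varphi_{w_j}(\op{Frob}_{hw_i})=\varphi_{w_i}(\op{Frob}_{hw_j})=-s_i(h)\qquad(i<j,\ h\neq1).
\end{equation}
Write $w_i=(\alpha_i)$. These conditions prescribe the values on the new Frobenius element of two families of characters of $\G_{M(\mu_p)}$. One consists of the Kummer characters of the $h\alpha_i$, and the other of the conjugates of the $\varphi_{w_i}$.

These characters are linearly independent on $\G_\Omega$. To see this, note that $\Gal(M(\mu_p)/M)$ has order prime to $p$ and acts on the two families through different characters. A relation therefore splits into a relation within each family. Within a family, each character ramifies at a prime at which $\Omega$ and the other characters do not. So the Chebotarev density theorem provides $w_j$.

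By the pigeonhole principle, $s_i=s_j$ for some $i<j$. By \eqref{mutual}, the character $\varphi:=\varphi_{w_i}+\varphi_{w_j}$ is locally trivial at $hw_i$ and $hw_j$ for all $h\neq1$. The double coset formula now shows that $\xi:=\op{cor}_{M/\Q}(\varphi\cdot\tau)$ has the required properties.
\end{proof}

When we apply this lemma repeatedly, we always put the ramified primes of the earlier classes into $S'$, and the fields they cut out over $M$ into $\Omega$. Each class is then locally trivial at the ramified primes of the others. Consequently any sum of these classes is allowable.

Assume now that $\pi$ is full. We view characters of $U$ as linear maps to $\F_p$. Consider the finitely many triples $\alpha=(E',\chi,\psi)$ in which
\begin{itemize}
\item $E'$ is either $E$ or its quadratic twist $E^K$,
\item $\chi:U\to\F_p$ is nonzero, with stabilizer $\widetilde H_\chi$ in $\widetilde H$, and
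\item $\psi$ is an absolutely irreducible representation of $\widetilde H_\chi$ on which $U$ acts through $\zeta^{\chi}$.
\end{itemize}
Let $F_\alpha\subseteq M$ be the fixed field of $\widetilde H_\chi$, and put
\[W_\alpha:=V_pE'\otimes(\psi\circ\pi),\qquad d_\alpha(\pi):=\dim H^1_f(F_\alpha,W_\alpha).\]
The representation $W_\alpha$ is irreducible. For any $\xi$, the map $\chi\circ\xi$ is a character of $\G_{F_\alpha}$. Replacing $\pi$ by $\xi\pi$ twists $W_\alpha$ by $\zeta^{\chi\circ\xi}$. If $\xi$ is allowable, this is a twist in the sense of Section \ref{s2}.

More generally, classes $\xi_1,\dots,\xi_l$ obtained from Lemma \ref{classes}, or sums of such classes, give the twist $\prod_i(1+X_i)^{\chi\circ\xi_i}$ over $R_l$. Its value at the vertex $J$ corresponds to $\sum_{i\in J}\xi_i$.

\begin{proposition}\label{drop}
Suppose that $d_\beta(\pi)>0$ for some triple $\beta$. Then there is an allowable class $\xi$ such that $d_\alpha(\xi\pi)\leq d_\alpha(\pi)$ for all $\alpha$, with strict inequality for $\alpha=\beta$.
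\end{proposition}

\begin{proof}
We write $F$, $W$ and $\chi$ for the objects attached to $\beta$.

\smallskip\noindent\emph{Step 1: the choice of lattice.}
By Proposition \ref{matrix}, there are nonzero classes $x\in H^1_f(F,W)$ and $y\in H^1_f(F,W^*)$. The image of $\gamma_0$ in $\Gal(\Omega_\infty/F)$ is central and acts as $-1$ on $W$ and $W^*$. Inflation--restriction therefore gives
\[H^1(F,T')=\op{Hom}_{\G_F}(\G_{\Omega_\infty},T')\]
for every stable lattice $T'$ in either space.

Let $T$ be the $\cO$-span of $x(\G_{\Omega_\infty})$. This is a stable lattice, since $W$ is irreducible, and $x\in\op{Sel}(T)$. Scale $y$ so that $y(\G_{\Omega_\infty})$ lies in $T^*$ but not in $\varpi T^*$. Then $y\in\op{Sel}(T^*)$. Denoting reduction modulo $\varpi$ by a bar, we find $\sigma,\sigma'\in\G_{\Omega_\infty}$ with
\begin{equation}\label{unit}
\langle\bar x(\sigma'),\bar y(\sigma)\rangle\neq0.
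\end{equation}
For the other triples, choose any stable lattices. Let $\bM_{\alpha,0}$ be the resulting matrices for the trivial twist over $\cO$, and let $s_\alpha$ be their sizes.

\smallskip\noindent\emph{Step 2: a nonzero sum.}
Let $h$ run over representatives of $\G_F\backslash\G_\Q$ that fix $\mu_p$, including $h=1$. Put $\chi_h(\tau):=\chi(h\tau)$ and $g^h:=hgh^{-1}$. For a function $P:\op{Hom}(U,\F_p)\to\F_p$, define
\[\Phi(P):=\sum_h\Big(P(\chi_h)\,\langle\bar x(\sigma'^h),\bar y(\sigma^h)\rangle+P(-\chi_h)\,\langle\bar x(\sigma^h),\bar y(\sigma'^h)\rangle\Big).\]
Since $|H|$ is odd, the elements $\pm\chi_h$ are all distinct. By \eqref{unit}, $\Phi$ is nonzero on the indicator function of $\chi$. That function is a polynomial without constant term. Hence $\Phi(P)\neq0$ for some monomial
\[P(\chi')=\chi'(\tau_0)\chi'(\tau_1)\cdots\chi'(\tau_k),\qquad 0\neq\tau_j\in U.\]

Appending $p-1$ copies of $\tau_0$ does not change the function $P$. We may therefore assume that $k\geq1$, and that $z^{k+1}$ is divisible by $\varpi$ times each nonzero elementary divisor of each $\bM_{\alpha,0}$. Choose $m$, and then $n$, such that
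\begin{equation}\label{constants}
\varpi z^{k+1}\mid p^m,\qquad n^k>D(\cO,m)\,(kn+1)^{k-1}\sum_\alpha s_\alpha^2.
\end{equation}

\smallskip\noindent\emph{Step 3: a first family of classes.}
We construct classes $\xi_{j,i}$, for $1\leq j\leq k$ and $1\leq i\leq n$, such that the matrices $\bM_\alpha$ over $R_{kn}$ satisfy
\begin{equation}\label{flat}
\bM_\alpha(Z)\equiv\bM_{\alpha,0}\pmod{p^m}\quad\text{for every $\alpha$ and every vertex }Z.
\end{equation}
We construct them one at a time. To obtain $\xi_{j,i}$, apply Lemma \ref{classes} many times with $c=1$ and $\tau=\tau_j$. Extend the matrices already chosen to the new variables. By Lemma \ref{CW}, some nonempty sum of the new classes changes none of their values at the old vertices modulo $p^m$. We take this sum to be $\xi_{j,i}$.

Let $g_{j,i}\in\G_{\Omega_\infty}$ be an inertia element with $\xi_{j,i}(g_{j,i})=\tau_j$. The other classes, as well as $\bar x$ and $\bar y$, vanish on all conjugates of $g_{j,i}$. Multiplying $\sigma$ and $\sigma'$ by such conjugates, we arrange that every $\xi_{j,i}$ vanishes on both. This does not change $\Phi$.

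\smallskip\noindent\emph{Step 4: a second family of classes.}
Let $I=(i_1,\dots,i_k)\in\{1,\dots,n\}^k$. The classes $\xi_{1,i_1},\dots,\xi_{k,i_k}$ define a twist of $T$ over
\[A_I:=R_k/\varpi=\F[X_1,\dots,X_k]/(X_1^2,\dots,X_k^2).\]
Its matrix is zero. Indeed, by \eqref{flat} and inclusion--exclusion, the nonconstant coefficients of the matrix over $R_k$ are divisible by $p^m/z^k$. So the vectors $\bar x$ and $\bar y$, viewed in $A_I^{s_\beta}$, define Selmer classes $x_I$ and $y_I$ lifting $\bar x$ and $\bar y$. Let $e_I$ and $r_I$ be attached to them as in Section \ref{s2}. Define
\[\sigma_I:=[g_{1,i_1},[g_{2,i_2},\dots,[g_{k,i_k},\sigma']\dots]],\qquad c_I:=[\sigma,\sigma_I].\]
For each $I$, let $\xi'_I$ be given by Lemma \ref{classes} with $c=c_I$ and $\tau=\tau_0$. Here we take $\Omega$ to contain the fields cut out by all the $r_{I'}$, and $S'$ to contain their ramified primes.

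Extend the matrices to these $n^k$ new variables. The first family has at most $(kn+1)^{k-1}$ vertices $Z$ with $|Z|<k$. By \eqref{constants} and Lemma \ref{CW}, there is a nonempty set $J$ of multi-indices such that adding
\[\xi':=\sum_{I'\in J}\xi'_{I'}\]
changes none of the matrices at these vertices modulo $p^m$. Fix $I=(i_1,\dots,i_k)\in J$, and put
\[\xi:=\xi_{1,i_1}+\dots+\xi_{k,i_k}+\xi'.\]

The $k+1$ summands of $\xi$ give matrices over $R_{k+1}$, whose last variable we call $Y$. They are congruent to $\bM_{\alpha,0}$ modulo $p^m$ at every vertex except the top one. Put $X:=X_1\cdots X_k$, and let $B_\alpha$ be the coefficient of $XY$. By inclusion--exclusion, the matrix over $R_{k+1}/\varpi$ is $XY\bar B_\alpha$. Likewise, the value $\bM_{\alpha,1}$ at the top vertex satisfies
\begin{equation}\label{top}
\bM_{\alpha,1}\equiv\bM_{\alpha,0}+z^{k+1}B_\alpha\pmod{\varpi z^{k+1}}.
\end{equation}

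\smallskip\noindent\emph{Step 5: the top coefficient.}
We apply Proposition \ref{variation} to $A_I$, $x_I$, $y_I$ and $\lambda=\chi\circ\xi'$. Each $\xi'_{I'}$ ramifies at two rational primes. Above each of them, the primes of $F$ are indexed by the representatives $h$. At the prime indexed by $h$, the Frobenius is $\gamma_0^hc_{I'}^h$ and $\lambda(t_u)=\chi_h(\tau_0)$. Hence
\begin{equation}\label{sum}
X\,\bar y^t\bar B_\beta\bar x=\pm2\sum_{I'\in J}\sum_h\chi_h(\tau_0)\,e_I(c_{I'}^h).
\end{equation}

The element $g_{j,i_j}^h$ acts on $T_{A_I}$ as $1+\chi_h(\tau_j)X_j$, and on $T^*_{A_I}$ as $1-\chi_h(\tau_j)X_j$. For $i\neq i_j$, the element $g^h_{j,i}$ acts trivially on both. If $g'$ acts trivially on both modules, then $x_I([g,g'])=(g-1)x_I(g')$, and similarly for $y_I$. It follows that $x_I$ and $y_I$ vanish on $\sigma_{I'}^h$ for $I'\neq I$, while
\[x_I(\sigma_I^h)=X\prod_{j=1}^k\chi_h(\tau_j)\cdot\bar x(\sigma'^h),\qquad y_I(\sigma_I^h)=(-1)^kX\prod_{j=1}^k\chi_h(\tau_j)\cdot\bar y(\sigma'^h).\]
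By \eqref{commutator}, the right side of \eqref{sum} is $\pm2X\Phi(P)$. Thus $y^tB_\beta x$ is a unit.

\smallskip\noindent\emph{Step 6: conclusion.}
Choose bases in which $\bM_{\alpha,0}=\left(\begin{smallmatrix}\delta&0\\0&0\end{smallmatrix}\right)$, with $\delta$ diagonal and nonsingular. Our choice of $k$ gives $z^{k+1}\delta^{-1}\equiv0\pmod\varpi$. By \eqref{top}, the upper left block of $\bM_{\alpha,1}$ is nonsingular. Its Schur complement is $z^{k+1}$ times a matrix congruent modulo $\varpi$ to the lower right block of $B_\alpha$.

So $\op{rank}\bM_{\alpha,1}\geq\op{rank}\bM_{\alpha,0}$ for all $\alpha$. For $\alpha=\beta$, that lower right block is nonzero modulo $\varpi$ by Step 5, because $x$ and $y$ lie in the kernels of $\bM_{\beta,0}$ and its transpose. The inequality is then strict.
\end{proof}

\begin{proof}[Proof of Theorem \ref{selmer}]
Apply Lemma \ref{classes} with $\tau$ running over a basis of $U$, and twist by the sum of the resulting classes. This makes $\pi$ full. Then apply Proposition \ref{drop} repeatedly, until every $d_\alpha$ is zero. By Shapiro's lemma, the group in the theorem is a direct sum of groups $H^1_f(F_\alpha,W_\alpha)$.
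\end{proof}

\section{\bf Stability of the analytic rank in extensions with Galois group $G$}\label{s4}

Let $p$ be admissible.

\begin{definition}
A pair $(F,K)$ is \emph{suitable} if the following conditions hold.
\begin{itemize}
\item $F/\Q$ is Galois of odd degree, and the prime factors of $Np$ split completely in $F$.
\item $K$ is an imaginary quadratic field of odd discriminant.
\item Exactly one prime factor of $N$ is inert in $K$. The other prime factors of $Np$, and all primes ramified in $F$, split in $K$.
\end{itemize}
\end{definition}

For such a pair, $F$ is totally real and $E_{/F}$ is modular, by solvable base change. Let $\Gamma_F\simeq\Z_p^{[F:\Q]+1}$ be the Galois group of the compositum of the cyclotomic and anticyclotomic $\Z_p$-extensions of the CM field $FK$. Put $\Lambda_F:=\cO[[\Gamma_F]]$, and let $\mathcal R_F$ be its localization at the augmentation ideal. This is a regular local ring, in which $p$ is invertible.

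Let $\chi$ be a finite order character of $\G_F$, locally trivial above $p$. Consider the Selmer complex over $FK$ of $T_pE\otimes\chi\otimes\Lambda_F$, with Greenberg's ordinary conditions at $p$ \cite{Nek1}. Since the unit root of Frobenius at $p$ is not a root of unity, there are no trivial zeros. The fiber of the complex at a finite order character $\nu$ of $\Gamma_F$, with $p$ inverted, has first cohomology group $H^1_f(FK,V_pE\otimes\chi\nu)$. Its second cohomology group has the same dimension, and the others vanish.

Over $\mathcal R_F$, the complex is therefore given by a square matrix, whose determinant we denote by $\cD(F,\chi)$. It is a unit exactly when $H^1_f(FK,V_pE\otimes\chi)=0$. The element $\cD(F,1)$ generates the localization of the characteristic ideal of the dual Selmer group of $E$ over the tower. This ideal is understood to be zero if the module is not torsion.

We use two results from Iwasawa theory.

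\begin{theorem}[{Hida \cite{Hida}; see \cite[Theorem A]{Dis}}]\label{padicL}
There are $\cL(F,\chi)\in\Lambda_F[1/p]$ and $\Omega_{F,\chi}\in\mathbb C^\times$ such that
\[\nu(\cL(F,\chi))=\Omega_{F,\chi}^{-1}\,\prod_{\mathfrak P\mid p}\epsilon(\nu_{\mathfrak P})\cdot L(E_{/FK},\chi\nu,1)\]
for all finite order characters $\nu$ of $\Gamma_F$. Here $\mathfrak P$ runs over the primes of $FK$ above $p$. The factor $\epsilon(\nu_{\mathfrak P})$ depends only on $E$ and on the character $\nu_{\mathfrak P}$ of $\Q_p^\times$.
\end{theorem}

\begin{theorem}[Wan]\label{wan}
If $(F,K)$ is suitable, then $\cL(F,1)$ divides $\cD(F,1)$ in $\mathcal R_F$.
\end{theorem}

\begin{proof}
This is \cite[Theorem 3]{Wan}, specialized to weight two as in \cite[\S3]{BCS} and then localized. We check the hypotheses.

The prime $p$ is unramified in $F$. The primes above $p$, and the primes ramified in $F/\Q$, split in $FK/F$. The extension $FK/F$ ramifies at a finite prime, so it does not lie in the narrow Hilbert class field. The form attached to $E_{/F}$ has trivial character, and is ordinary and distinguished at the primes above $p$. Its level is squarefree and prime to the relative discriminant, and exactly $[F:\Q]$ of its prime factors are inert. The residual representation has image $\op{GL}_2(\F_p)$ and ramifies at every prime dividing the level. In particular, $E_{/F}$ is a minimal modular lift.

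Wan omits finitely many Euler factors away from $p$ and normalizes the $p$-adic $L$-function differently. These changes are units of $\mathcal R_F$.
\end{proof}

\begin{lemma}\label{torsion}
If $(F,K)$ is suitable, then $\cD(F,1)\neq0$.
\end{lemma}

\begin{proof}
The number of real places of $F$ equals the number of inert primes dividing the level. So the anticyclotomic twists of $E_{/FK}$ of $p$-power conductor have sign $+1$. By Cornut and Vatsal \cite[Theorem 1.4]{CV}, some finite order anticyclotomic character $\nu$ of $\Gamma_F$ satisfies $L(E_{/FK},\nu,1)\neq0$. Since $\G_{FK}$ surjects onto $\op{Aut}(T_pE)$, Nekov\'a\v r's theorem \cite[Theorem A]{Nek2} gives $H^1_f(FK,V_pE\otimes\nu)=0$. The Selmer complex is thus acyclic at $\nu$, and hence at the generic point of $\Lambda_F$.
\end{proof}

Let $b(F,K)$ be the number of irreducible factors of $\cD(F,1)$ in $\mathcal R_F$, counted with multiplicity. The point of the next result is that its bound does not depend on $L$.

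\begin{proposition}\label{defect}
Let $(M,K)$ and $(L,K)$ be suitable pairs with $L/M$ abelian. Suppose that $H^1_f(MK,V_pE\otimes\chi)=0$ for all nontrivial characters $\chi$ of $\Gal(L/M)$. Then $L(E_{/M},\chi,1)=0$ for at most $b(M,K)$ characters $\chi$ of $\Gal(L/M)$.
\end{proposition}

\begin{proof}
Restriction $\Gamma_L\to\Gamma_M$ induces a local homomorphism $\mathcal R_L\to\mathcal R_M$. By base change for Selmer complexes and Shapiro's lemma, it sends $\cD(L,1)$ to a unit times $\prod_\chi\cD(M,\chi)$. By hypothesis, this is a unit times $\cD(M,1)$.

The prime $p$ splits completely in $LK$. Comparing the values in Theorem \ref{padicL} at all finite order characters of $\Gamma_M$, we see that the image of $\cL(L,1)$ is a nonzero constant times $\prod_\chi\cL(M,\chi)$. Theorem \ref{wan} for $L$ therefore gives
\[\prod_\chi\cL(M,\chi)\ \Big|\ \cD(M,1)\qquad\text{in }\mathcal R_M.\]
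So at most $b(M,K)$ of the factors are non-units. If $\cL(M,\chi)$ is a unit, then
\[L(E_{/M},\chi,1)\,L(E^K_{/M},\chi,1)=L(E_{/MK},\chi,1)\neq0.\qedhere\]
\end{proof}

We also need the following case of Neukirch's theorem on embedding problems.

\begin{theorem}[{Neukirch \cite{Neu}; \cite[Theorem 9.5.5]{NSW}}]\label{neukirch}
Let $G\to H$ be a surjection of finite solvable groups of odd order, and let $\bar\pi:\G_\Q\to H$ be surjective. Suppose that the restriction of $\bar\pi$ to every decomposition group lifts to $G$. Then $\bar\pi$ lifts to a surjection $\G_\Q\to G$. The local lifts may be prescribed, up to conjugacy, at finitely many primes.
\end{theorem}

From now on $G$ is as in Theorem \ref{main}. It has odd order, so it is solvable by the Feit--Thompson theorem. We enlarge $S$ to contain the prime factors of $2N\,|G|\cdot\#E(\Q_2)_{\mathrm{tors}}$.

\begin{theorem}\label{existence}
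There is a Galois extension $L/\Q$ with group $G$, split at all primes of $S$, such that $\ran(E/L)=\ran(E/\Q)$ and $\op{rank}E(L)=\op{rank}E(\Q)$.
\end{theorem}

\begin{proof}
Take a chief series $G=G_0\supset G_1\supset\dots\supset G_t=1$. We construct by induction surjections $\bar\pi_i:\G_\Q\to G/G_i$ such that
\begin{enumerate}
\item[(i)] $\bar\pi_i$ is trivial on the decomposition groups at $S$;
\item[(ii)] the restriction of $\bar\pi_i$ to every decomposition group lifts to $G$;
\item[(iii)] neither the rank nor the analytic rank of $E$ grows in the field cut out by $\bar\pi_i$.
\end{enumerate}
Suppose that $\bar\pi_i$ is given and cuts out $M$. Let $p$ be the exponent of $G_i/G_{i+1}$. By Theorem \ref{neukirch}, $\bar\pi_i$ has a lift to $G$ that is trivial at $S$. Let $\pi_0$ be the reduction of this lift modulo $G_{i+1}$. Choose $K$ such that $(L_{\pi_0},K)$ is suitable, and put $b:=b(M,K)$.

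Let $\widetilde H$ be the fiber product over $G/G_i$ of $b+1$ copies of $G/G_{i+1}$, and let $U:=(G_i/G_{i+1})^{b+1}$. Apply Theorem \ref{selmer} to $\pi=(\pi_0,\dots,\pi_0)$, with $n_0=|G|$ and with a set of primes containing $S$. We obtain a full modification $\pi'=(\pi'_0,\dots,\pi'_b)$.

The primes of $S$ split completely in $L_{\pi'}$, and the new ramified primes split in $K$. So $(L_{\pi'},K)$ is suitable, and Proposition \ref{defect} applies to $L_{\pi'}/M$. The $b+1$ fields $L_{\pi'_j}$ are linearly disjoint over $M$. Hence there is a $j$ such that
\begin{equation}\label{good}
L(E_{/M},\chi,1)\neq0\quad\text{and}\quad H^1_f(M,V_pE\otimes\chi)=0
\end{equation}
for every nontrivial character $\chi$ of $\Gal(L_{\pi'_j}/M)$. Put $\bar\pi_{i+1}:=\pi'_j$. It satisfies (i), and \eqref{good} gives (iii).

It remains to check (ii). Unramified local homomorphisms always lift, and complex conjugation has trivial image. At a prime ramified in $\pi_0$, the local homomorphism is conjugate to that of $\pi_0$, which lifts. At a new ramified prime $v$, the local image has order $p$ and $v\equiv1\pmod{|G|}$. Then $\Q_v^\times/(\Q_v^\times)^{|G|}\simeq(\Z/|G|\Z)^2$, so the local homomorphism lifts to a cyclic subgroup of $G$.
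\end{proof}

The first half of the following proof is Stark's argument with Heilbronn characters, which was applied to elliptic curves in \cite{MM}.

\begin{lemma}\label{heilbronn}
Every field $L$ as in Theorem \ref{existence} has properties (2) and (3) of Theorem \ref{main}.
\end{lemma}

\begin{proof}
By solvable base change and descent \cite[Lemma 1.4]{BGHT}, $E$ is modular over every subfield of $L$. By Brauer induction, each $L(E,\rho,s)$ is meromorphic. Consider the virtual character
\[\theta:=\sum_\rho\op{ord}_{s=1}L(E,\rho,s)\cdot\op{tr}\rho.\]
By Frobenius reciprocity, its restriction to a cyclic subgroup $C$ is $\sum_\chi\op{ord}_{s=1}L(E_{/L^C},\chi,s)\cdot\chi$, and these coefficients are nonnegative. Hence $|\theta(g)|\leq\theta(1)=\ran(E/L)$ for all $g\in G$. The average of $\theta$ over $G$ is $\ran(E/\Q)$, which equals $\theta(1)$. So $\theta$ is constant, which proves (2).

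The group $E(L)/E(\Q)$ is finite. Suppose that $P\in E(L)$ has prime order $\ell$ in this quotient. Then $gP-P$ has order $\ell$ for some $g\in G$. Since $L$ embeds in $\Q_2$, we get $\ell\in S$. The field $\Q(P)$ is unramified outside $N\ell$, and it lies in $L$, where the primes of $S$ split. So $\Q(P)=\Q$, a contradiction. This proves (3).
\end{proof}

\subsection*{An example}
The curve
\[E:y^2+y=x^3+x^2-2x\]
has $N=\Delta_E=389$, and its rank and analytic rank are both $2$. Counting points gives $a_7=-5$, $a_{11}=-4$ and $\#E(\F_2)=5$. For a semistable curve and $p\geq7$, the mod $p$ representation is surjective unless $p$ divides $\#E(\F_\ell)$ for all good primes $\ell\neq p$ \cite[\S5.4]{Serre1}. So $7$ and $11$ are admissible. Every nontrivial group of order $7^a11^b$ is therefore the Galois group of infinitely many fields $L$ with
\[\op{rank}E(L)=\op{ord}_{s=1}L(E_{/L},s)=2.\]

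\section{\bf A counting result}\label{s5}

\begin{theorem}\label{count}
If $G$ has a nontrivial normal $p$-subgroup, then
\[N_G(E;x)\gg x^{\frac{p}{(p-1)|G|}}(\log x)^{-1}.\]
\end{theorem}

\begin{proof}
Carry out the proof of Theorem \ref{existence} with a chief series whose last nontrivial term $U$ is a $p$-group. We obtain a homomorphism $\pi:\G_\Q\to G$ which is full with respect to $U$. It satisfies \eqref{good}, where $M$ is the fixed field of $U$. Let $S'$ be the union of $S$ with the set of primes ramified in $\pi$, and fix $0\neq\tau\in U$.

The characters $\varphi_w$ in the proof of Lemma \ref{classes} give a set of primes $v_1<v_2<\cdots$ of positive density, and classes $\xi_i=\op{cor}_{M/\Q}(\varphi_{w_i}\cdot\tau)$ with $w_i\mid v_i$. The class $\xi_i$ is locally trivial on $S'$ and ramifies exactly at $v_i$. Each $v_i$ splits completely in $L_\pi$ and has Frobenius $-1$ on $E[p]$. For a finitely supported vector $a=(a_i)$ over $\F_p$, put $\pi_a:=(\sum_ia_i\xi_i)\pi$. This homomorphism is full, and trivial at $S$.

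Let $\Gamma_n=(\Z/p\Z)^n$, with generators $g_1,\dots,g_n$, and let $\Gamma=\varprojlim\Gamma_n$. We identify $a$ with the character $g_i\mapsto\zeta^{a_i}$ of $\Gamma$. For nonzero $\chi:U\to\F_p$, consider the character
\begin{equation}\label{universal}
\zeta^{\chi\circ\pi}\prod_{i\leq n}g_i^{\,\chi\circ\xi_i}:\G_M\longrightarrow\cO[\Gamma_n]^\times.
\end{equation}
The determinants of the matrices of Proposition \ref{matrix} give an element $\Theta^{\mathrm{alg}}_\chi\in\cO[[\Gamma]]$. Its value at $a$ is nonzero exactly when $H^1_f(M,V_pE\otimes\zeta^{\chi\circ\pi_a})=0$.

For the analytic counterpart we use the Stickelberger elements of $E_{/M}$ \cite[Proposition 1.12, Lemma 2.7 and \S2.2]{BG}. They have three properties.
\begin{itemize}
\item They are integral after division by one fixed period.
\item The value at a primitive character is a nonzero multiple of the twisted central $L$-value.
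\item Adding a new good prime $w$ to the modulus multiplies the image at the old level by $a_w-\op{Frob}_w-\op{Frob}_w^{-1}$, up to a unit.
\end{itemize}
Take the modulus to be $v_1\cdots v_n$ times the conductor of $\chi\circ\pi$, and push forward along \eqref{universal}. For $w\mid v_i$, the Euler factor is congruent to $-4$ modulo the maximal ideal of $\cO[\Gamma_n]$, so it is a unit. After rescaling by units, we obtain an element $\Theta_\chi^{\mathrm{an}}\in\cO[[\Gamma]]$. Its value at $a$ is nonzero exactly when $L(E_{/M},\zeta^{\chi\circ\pi_a},1)\neq0$.

Put $\Theta:=\prod_{\chi\neq0}\Theta^{\mathrm{alg}}_\chi\Theta^{\mathrm{an}}_\chi$. By \eqref{good}, it is nonzero at $a=0$. Whenever it is nonzero at $a$, the field cut out by $\pi_a$ satisfies the conclusions of Theorem \ref{existence} and Lemma \ref{heilbronn}.

We now argue as in \cite{KN}. Divide $\Theta$ by the largest possible power of $\varpi$. Its image in $\F[\Gamma_{n}]$ is then nonzero for some $n$, which we fix. For $i>n$, consider the map $\cO[[\Gamma]]\to\cO[\Gamma_n]$ that fixes $g_1,\dots,g_n$, sends $g_i$ to $\zeta$, and sends the other generators to $1$. Modulo $\varpi$ it is the projection, so it does not kill $\Theta$. Hence $\Theta$ is nonzero at some vector $a$ with $a_i=1$ and with support in $\{1,\dots,n,i\}$.

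The corresponding field $L$ ramifies at $v_i$, so distinct indices $i>n$ give distinct fields. Its ramification index at $v_i$ is $p$, and its other ramified primes lie in a fixed finite set. Therefore
\[|\Delta_L|\ll v_i^{\,|G|(p-1)/p}.\]
There are $\gg y/\log y$ primes $v_i\leq y$, and the theorem follows.
\end{proof}

A nontrivial solvable group has a nontrivial normal $p$-subgroup for some $p$. This completes the proof of Theorem \ref{main}.

\end{document}
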